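\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Plog}{\mathcal{P}^1_{\log}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{deffo}[thm]{Definition}
\newtheorem{remm}[thm]{Remark}
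\numberwithin{equation}{section}

\title[Discontinuities of Lyapunov exponents]{An inverse theorem for discontinuities of Lyapunov exponents and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly when the Lyapunov exponents converge along a convergent sequence of probability measures on $\GL_d(\KK)$, where $\KK$ is any local field. The measures converge in the logarithmic Wasserstein topology, and we assume neither compact support nor irreducibility. The exponents fail to converge if and only if, in some exterior power, the sequence contains an approximate copy of Kifer's example. The continuity theorem of Avila, Eskin and Viana follows in a few lines. As applications, we prove continuity of the Lyapunov spectrum on representation varieties under a first moment condition, find all continuity points among unbounded $\SL_2$-cocycles, and prove continuity of the exponents of flat bundles over hyperbolic surfaces with cusps.
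\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Main abstract results}

Let $\KK$ be a local field and $V=\KK^d$, with the Euclidean norm if $\KK=\R$ or $\C$ and the maximum norm otherwise. Put $\ell(g)=\log\max\{\|g\|,\|g^{-1}\|\}$, and let $\Plog$ be the space of Borel probability measures $\mu$ on $\GL_d(\KK)$ with $\int\ell\,d\mu<\infty$. If $A_n=g_n\cdots g_1$ is a product of independent matrices with law $\mu$, the Lyapunov exponents $\lambda_1(\mu)\geq\dots\geq\lambda_d(\mu)$ are defined by
\[
\Lambda_i(\mu):=\lambda_1(\mu)+\dots+\lambda_i(\mu)=\lim_{n\to\infty}\frac1n\log\|\wedge^iA_n\|.
\]
The limit exists almost surely and in $L^1$ \cite{FKe}. We write $\mu_k\to\mu$ when $\mu_k$ converges weakly to $\mu$ and $\ell$ is uniformly integrable with respect to the $\mu_k$. This is convergence in the metric $W^1_{\log}$, the weakest of those studied by Hurtado and Raman \cite{HR}. We ask when it implies convergence of the exponents. The classical sufficient condition is irreducibility.

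\begin{thm}[\cite{FKi,Hen}]
Let $\KK=\R$. If $\mu_k\to\mu$ and $\supp\mu$ preserves no proper non-zero subspace, then $\lambda_1(\mu_k)\to\lambda_1(\mu)$.
\end{thm}

Kifer \cite{Kif} showed that some hypothesis is needed. Let $\mu_k$ give mass $1-1/k$ to $\diag(2,1/2)$ and mass $1/k$ to the rotation by $\pi/2$. The rare rotations carry the expanding axis to the contracting one, and $\lambda_1(\mu_k)=0$ for every $k$, whereas the limit measure has exponent $\log2$. The other main sufficient condition, due to Bocker and Viana for $d=2$ and to Avila, Eskin and Viana in general, restricts the supports.

\begin{thm}[\cite{BV,AEV}]\label{aev}
Let $\KK=\R$ or $\C$. If $\mu_k\to\mu$, all supports are compact, and $\supp\mu_k\to\supp\mu$ in the Hausdorff topology, then $\lambda_i(\mu_k)\to\lambda_i(\mu)$ for every $i$.
\end{thm}

We prove that Kifer's mechanism is the only source of discontinuity. Suppose that $\lambda_1(\mu)>\lambda_2(\mu)$. Call a subspace $W$ which is invariant under $\supp\mu$ \emph{slow} if the top exponent on $W$ is less than $\lambda_1(\mu)$, and \emph{fast} otherwise. There is a largest slow subspace $E$ (the equator of \cite{AEV}) and a smallest fast subspace $U$; see Section \ref{rmp}. For subspaces $W,W'$ we put
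\[
\delta(g;W,W')=\sup\{\dist(gx,W'):x\in W,\ \|x\|\leq1\},\qquad \delta_W(g)=\delta(g;W,W).
\]

\begin{deffo}
Let $\mu_k\to\mu$ with $\lambda_1(\mu)>\lambda_2(\mu)$. A \emph{Kifer sequence} for $(\mu_k)$ consists of integers $T_k\to\infty$ and subspaces $U_k,E_k\subset V$, defined along a subsequence, such that for some $c>0$:
\begin{enumerate}
\item[(K0)] $U_k$ converges to a subspace containing $U$, and $E_k$ converges to a subspace of $E$;
\item[(K1)] $\mu_k\{g:\max(\delta_{U_k}(g),\delta_{E_k}(g))>e^{-T_k}\}\leq 1/T_k$;
\item[(K2)] $\mu_k\{g:\delta(g;U_k,E_k)\leq e^{-T_k}\}\geq c/T_k$.
\end{enumerate}
\end{deffo}

Thus a fast and a slow subspace are preserved to precision $e^{-T}$ outside an event of probability $1/T$, and with comparable probability a single matrix sends the first into the second to the same precision. The conditions involve only one step of the walk $\mu_k$.

\begin{thm}\label{main}
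Let $\KK$ be any local field, and let $\mu_k\to\mu$ in $\Plog$.
\begin{enumerate}
\item If $\lambda_1(\mu)>\lambda_2(\mu)$, then $\lambda_1(\mu_k)\to\lambda_1(\mu)$ if and only if $(\mu_k)$ has no Kifer sequence.
\item In general, $\lambda_i(\mu_k)\to\lambda_i(\mu)$ for all $i$ if and only if $(\wedge^i_*\mu_k)$ has no Kifer sequence for any $i$ with $\lambda_i(\mu)>\lambda_{i+1}(\mu)$.
\end{enumerate}
\end{thm}

This identifies the compact families on which the law of large numbers is uniform.

\begin{cor}\label{lln}
For a compact set $\mathcal K\subset\Plog$ the following are equivalent:
\begin{enumerate}
\item every convergent sequence in $\mathcal K$ satisfies the criterion of Theorem \ref{main}(2);
\item all the $\lambda_i$ are continuous on $\mathcal K$;
\item $\sup_{\mu\in\mathcal K}\E\left|\frac1n\log\|\wedge^iA_n\|-\Lambda_i(\mu)\right|\to0$ for every $i$.
\end{enumerate}
\end{cor}

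The criterion is often easy to check. Each part of the next corollary takes a few lines.

\begin{cor}\label{classical}
Let $\KK$ be any local field.
\begin{enumerate}
\item A measure $\mu$ with $\lambda_1(\mu)>\lambda_2(\mu)$ is a continuity point of $\lambda_1$ on $\Plog$ if and only if $\dim U>\dim E$.
\item Theorem \ref{aev} holds over $\KK$.
\end{enumerate}
\end{cor}

The proof of Theorem \ref{main} is self-contained, so we obtain in particular a new proof of Theorem \ref{aev}. It is a compactness argument, and it gives no modulus of continuity and no rate in Corollary \ref{lln}.

\subsection{Background on random matrix products}

Near strongly irreducible and contracting measures, the dependence on the measure is well understood. Le Page \cite{LP} proved H\"older continuity of $\lambda_1$ under exponential moments. Hurtado and Raman \cite{HR} obtained uniform large deviation estimates for heavy tailed measures over local fields, and asked about uniform estimates when the stationary measure is not unique. For recent continuity results without compact support, under quasi-irreducibility assumptions, see \cite{BNM,DG}.

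At reducible measures the general results require compact support. Theorem \ref{aev} is proved in \cite{AEV} by an inductive construction of Margulis functions, which keep stationary measures away from $E$. Quantitative versions are due to Tall and Viana \cite{TV} and Duarte and Klein \cite{DK20} for $d=2$, and to Barrientos \cite{Bar} for simple exponents in any dimension. Without compactness, S\'anchez and Viana \cite{SV} proved upper semi-continuity in the Wasserstein topology and constructed discontinuities, including some in which the supports are close.

Our argument uses neither stationary measures nor Margulis functions. We follow the products through increasing time scales. At a scale $n$ where the norm still grows at the rate $\lambda_1(\mu)$, a zero--one law shows that there is a single subspace, almost invariant for a time of order $n$, outside which vectors grow at that rate. In the absence of a Kifer sequence the growth then persists for the whole lifetime of this subspace and of its dual counterpart. After that their dimensions must change, and this can happen only finitely often.

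Several ingredients are borrowed. Inequality (\ref{ap}) is a three-matrix form of the avalanche principle of Goldstein and Schlag \cite{GS}, and induction on scales is its standard use \cite{DK16}. The idea of comparing the time scale with the distance to reducibility appears for $d=2$ in \cite{DK20}. The zero--one law is modelled on those of L\'evy and Blumenthal, and we also adapt the proof of Ottaviani's maximal inequality.

\subsection{Unbounded cocycles}

Bocker and Viana asked whether continuity extends to unbounded cocycles satisfying an integrability condition (Problem 7.6(a) in the arXiv version of \cite{BV}). Theorem \ref{main} shows that the answer depends on the kind of perturbation. In finite-dimensional algebraic families, the first moment needed to define the exponents already suffices.

\begin{thm}\label{families}
Let $\KK$ be any local field.
\begin{enumerate}
\item Let $\Gamma$ be a finitely generated group with word length $|\cdot|$. Let $m_k,m$ be probability measures on $\Gamma$ such that $m_k\to m$ pointwise, $\sum|\gamma|m_k(\gamma)\to\sum|\gamma|m(\gamma)<\infty$, and $\supp m$ generates $\Gamma$. If $\rho_k\to\rho$ in $\Hom(\Gamma,\GL_d(\KK))$, then $\lambda_i((\rho_k)_*m_k)\to\lambda_i(\rho_*m)$ for all $i$.
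\item Let $\mathcal L$ be a finite-dimensional $\KK$-linear space of random $d\times d$ matrices $A$ with $\E\log^+\|A\|<\infty$. Then all Lyapunov exponents of the law of $A$ are continuous on $\{A\in\mathcal L:\det A=1\text{ a.s.}\}$.
\end{enumerate}
\end{thm}

For arbitrary uniformly small perturbations no moment condition suffices. What matters is the regularity of the tail, and in dimension two we find the exact condition.

\begin{thm}\label{sltwo}
On a fixed probability space, consider the random matrices $A\in\SL_2(\KK)$ with $\E\log\|A\|<\infty$, with the topology of uniform convergence. Then $\lambda_1$ is discontinuous at $A$ if and only if, in some fixed basis, $A=\diag(a,a^{-1})$ almost surely, $\E\log|a|>0$, and
\begin{equation}\label{overshoot}
\lim_{M\to\infty}\ \sup_{t\geq1}\ \frac{\P[\,|a|<1/(Mt)\,]}{\P[\,\max(|a|,|a|^{-1})>t\,]}>0\qquad(\text{with }0/0=0).
\end{equation}
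\end{thm}

\begin{remm}
Let $\KK=\R$. If $\log|a|$ is Gaussian, then $A$ is a continuity point. It is not one if $\log|a|-1$ is symmetric with tail $(1+s)^{-p}$, $p>1$, or $e^{-s^\theta}$, $0<\theta<1$. Nor is it one if $\E\log|a|>0$ and the values of $a$ are exactly $2$ and $2^{-j^2}$, $j\geq1$, however fast their probabilities decay.
\end{remm}

\subsection{Flat bundles over hyperbolic surfaces}

Let $\Sigma=\Gamma\backslash\HH^2$ be a hyperbolic surface of finite area, and fix $o\in\HH^2$. Let $\Hom_0$ be the set of representations $\rho:\Gamma\to\GL_d(\C)$ which send every parabolic element to a matrix whose eigenvalues have modulus one. These are the flat bundles with non-expanding cusp monodromy of Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}, who showed that their Lyapunov exponents over the geodesic flow are defined. Explicitly, if $\gamma_to$ is an orbit point nearest to $r(t)$, then for almost every unit speed geodesic $r$,
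\begin{equation}\label{chi}
\chi_1(\rho)+\dots+\chi_i(\rho)=\lim_{t\to\infty}\frac1t\log\|\wedge^i\rho(\gamma_t)^{-1}\|.
\end{equation}
These exponents are studied as functions of $\rho$ in \cite{DD,Cos}. The random walk used to model the geodesic flow has infinite support, even for closed $\Sigma$, so Theorem \ref{aev} does not apply.

\begin{thm}\label{flat}
The functions $\chi_1,\dots,\chi_d$ are continuous on all of $\Hom_0$.
\end{thm}

\subsection{Outline of the paper}
Section \ref{prelim} collects linear algebra and upper bounds. Section \ref{traps} contains the zero--one law, Proposition \ref{key}, which is the main technical result. In Section \ref{proofs} we prove Theorem \ref{main} and its two corollaries. Section \ref{appl} contains the applications.

\section{Preliminaries and basic properties of almost invariant subspaces}\label{prelim}

\subsection{Conventions}
For each subspace $W$ we fix a projection $P_W$ onto $W$ such that $\|P_W\|\leq1$ and $Q_W=I-P_W$ satisfies $\|Q_Wx\|=\dist(x,W)$. It is the orthogonal projection in the Archimedean case. Otherwise it exists because the unit ball of $W$ is a direct summand of that of $V$. Thus $\delta(g;W,W')=\|Q_{W'}gP_W\|$, which is a seminorm in $g$. If $W_k\to W$, then $W_k=R_kW$ for isometries $R_k\to I$, so $\delta$ is jointly continuous. We also have $\|x\wedge z\|=\|x\|\dist(z,\KK x)$.

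We write $g^t$ for the transpose and $W^\perp\subset V^*$ for the annihilator. Then $\dist(f,W^\perp)=\|f|_W\|$ and $\delta(g;W,W')=\delta(g^t;W'^\perp,W^\perp)$. In particular $\|Q_Wg\|=\|g^tP_{W^\perp}\|$.

\begin{lem}\label{linalg}
For invertible $g,h$, subspaces $W,W'$, and composable linear maps $B,A,C$,
\begin{align}
\delta(gh;W,W')&\leq\delta(g;W,W')\|h\|+\|g\|\,\delta_W(h),\label{prod}\\
\delta_W(g^{-1})&\leq2\|g^{-1}\|^2\delta_W(g),\label{inv}\\
\delta(I;W,W')&\leq2e^{3\ell(g)}\big(\delta(g;W,W')+\delta_W(g)\big),\label{incomp}\\
\|BA\|\,\|AC\|&\leq\|A\|\,\|BAC\|+\|B\|\,\|\wedge^2A\|\,\|C\|.\label{ap}
\end{align}
In (\ref{ap}), $C$ may be a vector and $B$ may be a covector.
\end{lem}
\begin{proof}
For (\ref{prod}), insert $P_W+Q_W$ between $g$ and $h$. Inequality (\ref{inv}) is trivial unless $\|g^{-1}\|\delta_W(g)\leq1/2$. In that case $\tilde g=g-Q_WgP_W$ is invertible, preserves $W$, and satisfies $\|\tilde g^{-1}-g^{-1}\|\leq2\|g^{-1}\|^2\delta_W(g)$. Taking $h=g^{-1}$ in (\ref{prod}) gives (\ref{incomp}).

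For (\ref{ap}) we may assume $AC\neq0$. Choose $x=Cv$ with $\|v\|=1$ and $\|Ax\|=\|AC\|$, and a unit vector $z$ with $\|BAz\|=\|BA\|$. Projecting onto $\KK Ax$ gives $Az=tAx+w$, with $|t|\|Ax\|\leq\|A\|$ and $\|w\|\|Ax\|=\|Ax\wedge Az\|\leq\|\wedge^2A\|\|C\|$. Now apply $B$ and multiply by $\|Ax\|$.
\end{proof}

\subsection{Random matrix products}\label{rmp}
Let $W$ be invariant under $\supp\mu$, and let $\lambda',\lambda''$ be the top exponents on $W$ and $V/W$ (equal to $-\infty$ on the zero space). For independent copies $A,B$ of $A_n$,
\[
\|BA\|\leq\|BP_W\|\|A\|+\|B\|\|Q_WA\|,\qquad\|AP_W\|\|Q_WA\|\leq\|\wedge^2A\|.
\]
Hence $\max(\lambda',\lambda'')=\lambda_1(\mu)$ and $\min(\lambda',\lambda'')\leq\lambda_2(\mu)$. If $\lambda_1(\mu)>\lambda_2(\mu)$, it follows that $W$ is slow exactly when $\lambda'\leq\lambda_2(\mu)$, and fast exactly when $\lambda''\leq\lambda_2(\mu)$. So sums of slow subspaces are slow, and intersections of fast subspaces are fast. This gives the subspaces $E$ and $U$, and $U\not\subset E$. The transposed measure has the same exponents, and $W$ is fast if and only if $W^\perp$ is slow for it.

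By subadditivity, $\Lambda_i$ is the infimum over $n$ of the continuous functions $\frac1n\E\log\|\wedge^iA_n\|$. So it is upper semi-continuous on $\Plog$. If $\mu_k\to\mu$, uniform integrability gives
\begin{equation}\label{ui}
\lim_{T\to\infty}T\sup_k\mu_k\{\ell>cT\}=0\qquad\text{for every }c>0.
\end{equation}

\begin{lem}\label{upper}
Let $\nu_k\to\nu$ in $\Plog$, let $h=h_k\to\infty$, and let $g_1,\dots,g_h$ be independent with law $\nu_k$. Then $\frac1h\sum_j\ell(g_j)\to\int\ell\,d\nu$ in $L^1$, and $\E\big(\frac1h\log\|\wedge^i(g_h\cdots g_1)\|-\Lambda_i(\nu)\big)^+\to0$.
\end{lem}
\begin{proof}
By truncation and Chebyshev's inequality, the law of large numbers holds in $L^1$ for uniformly integrable triangular arrays with i.i.d.\ rows. This is the first claim. For the second, cut the product into blocks of a fixed length $b$ and a remainder. Apply the same law to the logarithms of the norms of the blocks, and let $b\to\infty$.
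\end{proof}

\subsection{Scales}
Until the end of Section \ref{conclusion} we fix $\mu_k\to\mu$ and write
\[
\lambda=\lambda_1(\mu),\qquad\Delta=\lambda-\lambda_2(\mu)>0,\qquad L=\int\ell\,d\mu,\qquad\kappa=\frac1{2L+1}.
\]
All exponents of $\mu$ lie in $[-L,L]$. Vectors, subspaces, events and times now depend on $k$, which we usually omit. In particular $A_n=g_n\cdots g_1$, where the $g_j$ have law $\mu_k$.

To avoid repeated passage to subsequences, we fix a non-principal ultrafilter and take all limits in $k$ along it. Statements about sequences are required to hold for \emph{most} $k$, that is, on a set in the ultrafilter. Every sequence of subspaces then has a dimension and a limit, and Lemma \ref{upper} holds with the same proof. We use two principles.

\begin{itemize}
\item \emph{Diagonalization.} If each of the properties $\Pi_1,\Pi_2,\dots$ holds for most $k$, then there are $j_k\to\infty$ such that $\Pi_1,\dots,\Pi_{j_k}$ hold at $k$, for most $k$. (Take the largest such $j_k\leq k$.)
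\item \emph{Uniformity.} If a probability or an expectation tends to zero for every choice of parameters from given sets $S_k$, then so does its supremum over $S_k$. The parameters may therefore be random, provided they are independent of the rest.
\end{itemize}

A \emph{scale} is a sequence of positive integers $n\to\infty$. We write $n\ll T$ if $n/T\to0$, and $n\asymp T$ if the limit is finite and positive. For random variables, $Y\leq e^{a+o(n)}$ means that $\P[Y\leq e^{a+\ve n}]\to1$ for every $\ve>0$, and similarly for lower bounds. By diagonalization one may replace $\ve$ by some sequence $\ve_k\to0$. Lemma \ref{upper} shows that, for all integers $0\leq h=O(n)$,
\begin{equation}\label{ub}
\|A_h\|\leq e^{h\lambda+o(n)},\qquad\|\wedge^2A_h\|\leq e^{h(2\lambda-\Delta)+o(n)},\qquad\prod_{j\leq h}e^{\ell(g_j)}\leq e^{hL+o(n)}.
\end{equation}

\subsection{Almost invariant subspaces}\label{regular}
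Let $T$ be a scale. We call $W$ \emph{$T$-invariant} if $\mu_k\{\delta_W>e^{-T}\}\leq1/T$. By weak convergence, $\lim W$ is then invariant under $\supp\mu$. A \emph{regular set} for $W$ is a Borel set
\[
\cR\subset\{\delta_W\leq e^{-T},\ \ell\leq T/2\}\qquad\text{with}\qquad\mu_k(\cR)\geq1-2/T.
\]
Such sets exist by (\ref{ui}). Given one, we write $X_h$ for a product of $h$ independent matrices with law $\mu_k$ conditioned on $\cR$. The conditioned laws converge to $\mu$, so (\ref{ub}) holds for $X_h$. For $g\in\cR$, the matrix $\tilde g=g-Q_WgP_W$ preserves $W$, is invertible, and satisfies $\ell(\tilde g)\leq\ell(g)+1$. Let $\tilde X_h$ be the corresponding product of the $\tilde g_j$.

\begin{lem}\label{block}
If $h\leq\kappa T$ is a scale, then $\|X_h-\tilde X_h\|\leq e^{-hL-\kappa T+o(h)}$. If moreover $\lim W$ is slow, then $\|X_hP_W\|\leq e^{h(\lambda-\Delta)+o(h)}$.
\end{lem}
\begin{proof}
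Telescoping gives $\|X_h-\tilde X_h\|\leq he^{-T}\prod_j(e^{\ell(g_j)}+e^{-T})\leq e^{-T+hL+o(h)}$, and $T-2hL\geq\kappa T$. Identify $W$ with $\lim W$ by isometries tending to $I$. The laws of $\tilde g|_W$ then converge in $\Plog$ to the restriction of $\mu$ to $\lim W$, whose top exponent is at most $\lambda-\Delta$. Lemma \ref{upper} gives the required bound for $\tilde X_hP_W$, and the error is smaller because $\lambda-\Delta\geq-L$.
\end{proof}

\section{Good scales and a zero--one law for slow vectors}\label{traps}

\subsection{Good scales}
\begin{deffo}
A scale $n$ is \emph{good} if $\frac1n\log\|A_n\|\to\lambda$ in probability.
\end{deffo}
By Lemma \ref{upper} this is equivalent to $\lim\frac1n\E\log\|A_n\|\geq\lambda$. A scale is good for $(\mu_k)$ if and only if it is good for the transposed measures.

\begin{lem}\label{good}
Good scales exist. If $n$ is good, then $\|A_h\|\geq e^{h\lambda-o(n)}$ for all $h=O(n)$. In particular every scale $h\asymp n$ is good, and some scale $n'\gg n$ is good.
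\end{lem}
\begin{proof}
For fixed $j$ we have $\lim\frac1j\E\log\|A_j\|\geq\lambda$, so diagonalization gives a good scale. Let $n$ be good. For $h\leq n$, the lower bound follows from $\|A_n\|\leq\|g_n\cdots g_{h+1}\|\|A_h\|$ and (\ref{ub}). Now apply (\ref{ap}) to three consecutive blocks of length $h=\lfloor n/2\rfloor$. The left side is at least $e^{4h\lambda-o(n)}$, and the last term is at most $e^{4h\lambda-h\Delta+o(n)}$. So $3h$ is good. Finitely many repetitions reach any $h=O(n)$. Finally, diagonalize over the good scales $jn$ to obtain $n'$.
\end{proof}

\subsection{Traps}
Fix a good scale $n$. We say that a random variable $Z\geq0$ is \emph{small on} an event $G$ if
\[
\lim_{c\downarrow0}\ \lim_k\ \P[G\cap\{Z>e^{-cn}\}]=0,
\]
and \emph{small} if this holds with $G$ the whole space. Smallness is preserved by finite sums and by multiplication by factors which are at most $e^{o(n)}$. If $Z$ is small and $\ve_k\to0$, then $\P[Z>e^{-\ve_kn}]\to0$. If $Y+Z\geq e^{-o(n)}$ and $Z$ is small, then $Y\geq e^{-o(n)}$.

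\begin{deffo}
A subspace $F$ is a \emph{trap} at scale $n$ if $e^{-n\lambda}\|A_nP_F\|$ is small. Let $a(n)$ be the largest dimension of a trap, and call any trap of this dimension \emph{maximal}. Let $b(n)$ be the corresponding dimension for the transposed measures.
\end{deffo}
The zero subspace is a trap, and $V$ is not.

\begin{prop}\label{key}
Let $F$ be a maximal trap at a good scale $n$.
\begin{enumerate}
\item If $\|x\|=1$, $P_Fx=0$ and $h\leq n$, then $\dist(A_hx,F)\geq e^{h\lambda-o(n)}$.
\item There is $c\in(0,1)$ such that $\mu_k\{\delta_F>e^{-cn}\}\leq1/(cn)$.
\item The subspace $\lim F$ is invariant and slow.
\end{enumerate}
\end{prop}

We begin with the only use of maximality.

\begin{lem}\label{enter}
Let $m=o(n)$ and $\|x\|\leq1$, and let $G$ be an event determined by $g_1,\dots,g_m$. If $e^{-n\lambda}\|A_nx\|$ is small on $G$, then $\dist(A_mx,F)$ is small on $G$. Consequently $\delta_F(A_m)$ and $\delta_F(A_m^{-1})$ are small for every $m=o(n)$.
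\end{lem}
\begin{proof}
Put $Y=A_mx$ and $B=g_{m+n}\cdots g_{m+1}$. Then $B$ is a copy of $A_n$ independent of $(Y,G)$. Since $BY=g_{m+n}\cdots g_{n+1}A_nx$, the variable $e^{-n\lambda}\|BY\|$ is small on $G$.

Suppose that $\dist(Y,F)$ is not small on $G$. By diagonalization there are $\eta>0$ and $\ve_k\to0$ such that
\[
G'=G\cap\{\dist(Y,F)>e^{-\ve_kn},\ \|Y\|\leq e^{\ve_kn}\}
\]
has probability at least $\eta$. For each $j\geq1$ choose $c_j>0$ so that the function $q_j(y)=\P[\|By\|>e^{n(\lambda-c_j)}]$ satisfies $\lim\E[1_Gq_j(Y)]<4^{-j}\eta$. By diagonalization there are $J_k\to\infty$ with
\[
\E\Big[1_{G'}\sum_{j\leq J_k}2^jq_j(Y)\Big]<\eta\leq\P[G'].
\]
So $Y$ takes on $G'$ a value $y$ with $q_j(y)\leq2^{-j}$ for all $j\leq J_k$. For this deterministic sequence of vectors, $e^{-n\lambda}\|A_ny\|$ is small, $\|y\|\leq e^{o(n)}$, and $\|Q_Fy\|\geq e^{-o(n)}$. As $F$ is a trap, $e^{-n\lambda}\|A_nQ_Fy\|/\|Q_Fy\|$ is small too. Hence $F\oplus\KK y$ is a trap, contrary to maximality.

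For the last assertion, take $G$ to be the whole space and $x$ to be a column of $P_F$. Then use (\ref{inv}) and (\ref{ub}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
(1) The point is that whether $x$ grows slowly up to time $n$ is decided by the first $o(n)$ steps. Put $Z_m=e^{-m\lambda}\|A_mx\|$ and $Z=Z_n$. For $m\leq n$ write $A_n=BA_m$, and apply (\ref{ap}) to $B$, $A_m$ and $x$. With (\ref{ub}) this gives the second of the inequalities
\begin{equation}\label{local}
Z\leq e^{o(n)}Z_m,\qquad Z_m\leq e^{o(n)}\big(Z+e^{-m\Delta}\big).
\end{equation}
The first is submultiplicativity.

Let $p(c)=\lim\P[Z\leq e^{-cn}]$ and $s=\sup_{c>0}p(c)$. We claim that $s=0$. Choose $c_j\downarrow0$ with $c_j<\Delta/j$ and $p(c_j)\geq s-1/j$, and put $G_j=\{Z_{\lfloor n/j\rfloor}\leq e^{-c_jn/2}\}$. By (\ref{local}), for each fixed $j$ and up to events whose probability tends to zero,
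\[
\{Z\leq e^{-c_jn}\}\subset G_j\subset\{Z\leq e^{-c_jn/4}\}.
\]
Since $p(c_j/4)\leq s$, for most $k$ we have
\[
\P[G_j]\geq s-2/j,\qquad\P[G_j\cap\{Z>e^{-c_in}\}]\leq2/i\quad\text{for all }i\leq j.
\]
Diagonalize, and put $G=G_{j_k}$ and $m=\lfloor n/j_k\rfloor=o(n)$. Then $G$ is determined by $g_1,\dots,g_m$, we have $\lim\P[G]\geq s$, and $Z$ is small on $G$. By Lemma \ref{enter}, the right side of
\[
1=\dist(x,F)\leq\|A_m^{-1}\|\dist(A_mx,F)+\delta_F(A_m^{-1})\|A_mx\|
\]
is small on $G$. So $\P[G]\to0$ and $s=0$. In other words, $\|A_nx\|\geq e^{n\lambda-o(n)}$.

Now let $h\leq n$. Inequality (\ref{ap}) for $g_{n+h}\cdots g_{n+1}$, $A_n$ and $x$, together with Lemma \ref{good}, gives $\|A_{n+h}x\|\geq e^{(n+h)\lambda-o(n)}$. Write $A_{n+h}=B'A_h$, where $B'$ is a copy of $A_n$. Then
\[
\|A_{n+h}x\|\leq\|B'P_F\|\|A_h\|+\|B'\|\dist(A_hx,F).
\]
After division by $e^{(n+h)\lambda}$ the first term on the right is small, and (1) follows.

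(2) If not, diagonalization gives $c_k\to0$ with $\mu_k\{\delta_F>e^{-c_kn}\}>1/(c_kn)$. Let $m=\lceil c_kn\rceil=o(n)$. With probability at least $1-1/e$, some $g_j$ with $j\leq m$ has $\delta_F(g_j)>e^{-c_kn}$. Choose $\ve_k\geq c_k$ with $\ve_k\to0$ so slowly that $D=e^{\ve_kn}\to\infty$ and $\prod_{j\leq m}e^{\ell(g_j)}\leq D$ with probability tending to one.

Suppose that both events occur. By (\ref{prod}) and (\ref{inv}), any two products $R,R'$ of consecutive factors of $A_m$ satisfy
\[
\max\big(\delta_F(RR'^{-1}),\delta_F(R'^{-1}R)\big)\leq D^4\max\big(\delta_F(R),\delta_F(R')\big).
\]
As $g_j=A_jA_{j-1}^{-1}$, the stopping time $\tau=\min\{i:\delta_F(A_i)>D^{-5}\}$ is at most $m$. As $A_\tau=(g_m\cdots g_{\tau+1})^{-1}A_m$, one of $\delta_F(A_m)$ and $\delta_F(g_m\cdots g_{\tau+1})$ exceeds $D^{-9}$. By the strong Markov property, this has probability at most $2\max_{i\leq m}\P[\delta_F(A_i)>D^{-9}]$. That tends to zero by Lemma \ref{enter} and uniformity, a contradiction.

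(3) By (2), $F$ is $T$-invariant for $T=\lfloor cn\rfloor$, so its limit is invariant. Suppose the limit is fast, and let $h=\lfloor\kappa T\rfloor$. Lemma \ref{block}, applied to the transposes and $F^\perp$, gives $\|Q_FX_h\|\leq e^{h(\lambda-\Delta)+o(n)}$. The first $h$ factors all lie in the regular set with probability at least $(1-2/T)^h$, which is bounded below. This contradicts (1).
\end{proof}

\section{Proof of the inverse theorem}\label{proofs}

We call $(U',E')$ a \emph{$T$-pair} if it satisfies (K0) and (K1) for the scale $T$. Then $E'$ is $T$-invariant with slow limit, and so is $U'^\perp$ for the transposed measures. For both we use the regular set
\[
\cR=\{\delta_{U'}\leq e^{-T},\ \delta_{E'}\leq e^{-T},\ \ell\leq T/2\},
\]
and we put $M=\lfloor\kappa T\rfloor$.

\subsection{A Kifer sequence forces a discontinuity}
Suppose that $(U',E',T)$ is a Kifer sequence, and pass to the subsequence on which it is defined. By (K2), (\ref{ui}) and diagonalization, there are $\ve_k\to0$ such that
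\[
\mathcal S=\{g:\delta(g;U',E')\leq e^{-T},\ \ell(g)\leq\ve_kT\}
\]
has measure at least $c/(2T)$. Since $U\not\subset E$, we have $\lim\delta(I;U',E')>0$. So (\ref{incomp}) shows that $\mathcal S\cap\cR=\emptyset$.

For $M/3\leq j\leq2M/3$, consider the event that $g_j\in\mathcal S$ and all other factors of $A_M$ lie in $\cR$. These events are disjoint, and each has probability at least $\frac c{2T}(1-\frac2T)^M$. So their union has probability bounded below. Conditionally on one of them, $A_M=YgX$, where $g\in\mathcal S$ and $X,Y$ are products of the kind considered in Section \ref{regular}. By Lemma \ref{block} and its transpose, uniformly in $j$,
\begin{align*}
\|YgX\|&\leq\|Y\|\|g\|\|Q_{U'}X\|+\|YP_{E'}\|\|g\|\|X\|+\|Y\|\,\delta(g;U',E')\,\|X\|\\
&\leq\exp\big(M\lambda-\min(M\Delta/3,T)+o(T)\big).
\end{align*}
Thus $M$ is not good, and $\lim\lambda_1(\mu_k)\leq\lim\frac1M\E\log\|A_M\|<\lambda$.

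\subsection{Growth during the lifetime of a trap}
We turn to the converse. First we carry Proposition \ref{key}(1) to longer times.

\begin{lem}\label{long}
Let $n$ be good and $T\gg n$. Let $W$ be $T$-invariant, with slow limit and $\dim W=a(n)$, and fix a regular set for $W$. If $h\leq\kappa T$, $h\asymp T$, $\|x\|=1$ and $\dist(x,W)\geq e^{-o(T)}$, then $\|X_hx\|\geq e^{h\lambda-o(T)}$.
\end{lem}
\begin{proof}
The laws of $A_n$ and $X_n$ differ by at most $2n/T\to0$ in total variation. So Lemma \ref{block} shows that $W$ is a trap at scale $n$, and it is maximal by its dimension. Let $\bar X_j$ be the map induced by $\tilde X_j$ on $V/W$. By Proposition \ref{key}(1), (\ref{ub}) and the first part of Lemma \ref{block}, $\frac1n\log\|\bar X_nv\|\to\lambda$ in probability for every sequence of unit vectors $v\in V/W$. These variables are dominated by $\frac1n\sum_{j\leq n}(\ell(g_j)+1)$, which converges in $L^1$. By uniformity,
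\[
\sup_{\|v\|=1}\E\big|\log\|\bar X_nv\|-n\lambda\big|=o(n).
\]
Cut $\bar X_h$ into independent blocks of length $n$ and a remainder, and apply this bound to each block conditionally on the earlier ones. If $\bar x$ is the image of $x$ in $V/W$, we get
\[
\E\Big|\log\frac{\|\bar X_h\bar x\|}{\|\bar x\|}-h\lambda\Big|\leq\frac hn\,o(n)+O(n)=o(T).
\]
Finally, $\|X_hx\|\geq\|\bar X_h\bar x\|-\|X_h-\tilde X_h\|$. The last term is at most $e^{h\lambda-\kappa T+o(T)}$ by Lemma \ref{block}.
\end{proof}

\begin{prop}\label{propagate}
Suppose there is no Kifer sequence. Let $n$ be good, and let $(U',E')$ be a $T$-pair with $n=O(T)$, $\dim E'=a(n)$ and $\codim U'=b(n)$. Then $T$ is good.
\end{prop}
\begin{proof}
By Lemma \ref{good} we may assume $T\gg n$, and it suffices to prove that $M$ is good. For each fixed $j$ we have $T\mu_k\{\delta(g;U',E')\leq e^{-T/j}\}\to0$. Otherwise $(U',E',\lfloor T/j\rfloor)$ would be a Kifer sequence along a suitable subsequence. By (\ref{ui}) and diagonalization there are $\ve_k\to0$ such that, with probability tending to one, every factor $g$ of $A_M$ satisfies
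\begin{equation}\label{harmless}
\delta(g;U',E')\geq e^{-\ve_kT},\qquad\ell(g)\leq\ve_kT.
\end{equation}

Call the factors outside $\cR$ exceptional. Each factor is exceptional with probability at most $2/T$. Fix a small $\eta>0$. Outside an event of probability $O(\eta)$, the exceptional positions are more than $\eta T$ away from each other and from $0$ and $M+1$. Condition on these positions and on the exceptional values $w_1,\dots,w_r$, assumed to satisfy (\ref{harmless}). Then $r\leq1/\eta$ and
\[
A_M=X^{(r)}w_rX^{(r-1)}\cdots w_1X^{(0)},
\]
where the $X^{(i)}$ are independent copies of $X_{h_i}$ and $\eta T-1\leq h_i\leq\kappa T$. By uniformity, and since $\eta$ is arbitrary, it suffices to show that $\|A_M\|\geq e^{M\lambda-o(T)}$ for every sequence of such conditionings.

Take a unit vector $v_0$ with $P_{E'}v_0=0$. Put $v_{i+1}=w_{i+1}X^{(i)}v_i$ and $H_i=h_0+\dots+h_{i-1}$. By (\ref{ub}), $\|v_i\|\leq e^{H_i\lambda+o(T)}$. We show by induction that
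\begin{equation}\label{ind}
\dist(v_i,E')\geq e^{H_i\lambda-o(T)}.
\end{equation}
This holds for $i=0$. Assume it for $i$, and write $X=X^{(i)}$. As $X$ is independent of $v_i$, Lemma \ref{long} gives
\begin{equation}\label{right}
\|Xv_i\|\geq e^{H_{i+1}\lambda-o(T)}.
\end{equation}
If $i<r$, choose a unit covector $\varphi\in E'^\perp$ for which $f=\varphi\circ w_{i+1}$ satisfies $\|f|_{U'}\|=\delta(w_{i+1};U',E')$. By (\ref{harmless}), $\|f\|\leq e^{o(T)}$ and $\dist(f,U'^\perp)\geq e^{-o(T)}$. Lemma \ref{long} for the transposes gives $\|fX\|\geq e^{h_i\lambda-o(T)}$. Now (\ref{ap}) reads
\[
\|fX\|\,\|Xv_i\|\leq\|X\|\,|fXv_i|+\|f\|\,\|\wedge^2X\|\,\|v_i\|.
\]
The last term is at most $e^{-h_i\Delta+o(T)}$ times the left side. So $\dist(v_{i+1},E')\geq|fXv_i|\geq e^{H_{i+1}\lambda-o(T)}$, which is (\ref{ind}) for $i+1$. Inequality (\ref{right}) for $i=r$ finishes the proof, since $H_{r+1}=M-r$.
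\end{proof}

\subsection{Every discontinuity comes from a Kifer sequence}\label{conclusion}
Suppose that there is no Kifer sequence but $\lambda_1(\mu_k)\not\to\lambda$. By upper semi-continuity we may pass to a subsequence with $\lim\lambda_1(\mu_k)<\lambda$. Choose integers $N_k$ such that $\frac1n\E\log\|A_n\|\leq\lambda_1(\mu_k)+1/k$ for all $n\geq N_k$. Then every good scale satisfies $n<N$.

Fix $u\in U\setminus E$ and put $r_0=\dist(u,E)>0$. Call a pair of subspaces $(U',E')$ \emph{admissible} if $\dist(u,U')\leq r_0/3$ and $\dist(u,E')\geq2r_0/3$. For $0\leq a,b\leq d$, let $T_k(a,b)$ be the largest positive integer $T\leq N_k$ for which some admissible pair with $\dim E'=a$ and $\codim U'=b$ satisfies (K1). Put $T_k(a,b)=0$ if there is none.

If $T(a,b)\to\infty$, the pairs realizing it form a $T(a,b)$-pair. Indeed, their limits are invariant. By admissibility $\lim U'\not\subset E$ and $\lim E'\not\supset U$, so the first limit is fast and the second is slow.

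Let $n$ be any good scale. Take maximal traps $F$ for the measures and $F^*$ for their transposes. By Proposition \ref{key}(2) and (3), the pair $((F^*)^\perp,F)$ is admissible and satisfies (K1) with $T=\lfloor cn/2\rfloor\leq N$, for some $c\in(0,1)$. Together with Proposition \ref{propagate}, this shows that
\begin{equation}\label{final}
n=O\big(T(a(n),b(n))\big)\qquad\text{and}\qquad T(a(n),b(n))\text{ is a good scale.}
\end{equation}
Good scales exist, so some of the finitely many sequences $T(a,b)$ are good scales. Let $T^*$ be the largest of these. By Lemma \ref{good} there is a good scale $n\gg T^*$, and this contradicts (\ref{final}). Part (1) of Theorem \ref{main} is proved.

\subsection{The full spectrum and the corollaries}
From here on, limits are ordinary limits.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Since $\ell(\wedge^ig)\leq i\ell(g)$, we have $\wedge^i_*\mu_k\to\wedge^i_*\mu$. If $\lambda_i(\mu)>\lambda_{i+1}(\mu)$, the top exponent $\Lambda_i(\mu)$ of $\wedge^i_*\mu$ is simple. By part (1), the criterion says exactly that $\Lambda_i(\mu_k)\to\Lambda_i(\mu)$ at all such $i$. This convergence is automatic for $i=0$ and $i=d$. Between two consecutive indices of these kinds, $i\mapsto\Lambda_i(\mu)$ is affine and $i\mapsto\Lambda_i(\mu_k)$ is concave. So the criterion implies $\liminf\Lambda_i(\mu_k)\geq\Lambda_i(\mu)$ for every $i$, and upper semi-continuity concludes the proof.
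\end{proof}

\begin{proof}[Proof of Corollary \ref{lln}]
Conditions (1) and (2) are equivalent by Theorem \ref{main}. Under (3), $\Lambda_i$ is a uniform limit of continuous functions. Assume (2), and let $\mu_k\to\mu$ in $\mathcal K$ and $n=n_k\to\infty$. The variable $\frac1n\log\|\wedge^iA_n\|-\Lambda_i(\mu_k)$ has non-negative mean, and its positive part tends to zero in $L^1$ by Lemma \ref{upper}. So it tends to zero in $L^1$, and (3) follows by compactness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classical}]
(1) If $\dim U_k>\dim E_k$, then for every $g$ there is a unit vector $x\in U_k$ with $P_{E_k}gx=0$. Hence $\delta(g;U_k,E_k)\geq e^{-\ell(g)}$, and (K2) contradicts (\ref{ui}). So every Kifer sequence eventually satisfies
\begin{equation}\label{dims}
\dim U\leq\dim U_k\leq\dim E_k\leq\dim E.
\end{equation}
Conversely, if $\dim U\leq\dim E$, choose an invertible $g$ with $gU\subset E$. Let $\mu_k$ be $(1-1/k)\mu$ plus an atom of mass $1/k$ at $g$. Then $(U,E,k)$ is a Kifer sequence.

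(2) The hypotheses pass to exterior powers. Given a Kifer sequence, (K2) provides $g_k\in\supp\mu_k$ with $\delta(g_k;U_k,E_k)\to0$. Any limit point $g$ lies in $\supp\mu$ and satisfies $gU\subset E$. But $gU=U\not\subset E$.
\end{proof}

\section{Applications}\label{appl}

\subsection{Unbounded cocycles}
In algebraic families, a subspace which is almost preserved by the typical matrices is almost preserved by the rare ones. This excludes Kifer sequences.

\begin{lem}\label{crit}
Let $\mu_k\to\mu$ with $\lambda_1(\mu)>\lambda_2(\mu)$. Suppose that whenever $T_k\to\infty$ and $\mu_k\{\delta_{W_k}>e^{-T_k}\}\leq1/T_k$ along a subsequence, we have $T_k\,\mu_k\{\delta_{W_k}>e^{-T_k/2}\}\to0$ along it. Then there is no Kifer sequence.
\end{lem}
\begin{proof}
In a Kifer sequence, $\delta(I;U_k,E_k)$ is bounded below. By (\ref{incomp}), for large $k$, each $g$ counted in (K2) has $\ell(g)>T_k/7$ or $\delta_{U_k}(g)>e^{-T_k/2}$. Both events have probability $o(1/T_k)$, contrary to (K2).
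\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
Both sets of hypotheses pass to exterior powers, so it suffices to check the condition of Lemma \ref{crit}. Let $W=W_k$ and $T=T_k$ be as there. Constants $C$ do not depend on $k$.

(1) We have $\ell(\rho_k(\gamma))\leq C|\gamma|$, and $|\gamma|$ is uniformly integrable for the $m_k$. So $(\rho_k)_*m_k\to\rho_*m$. Choose a finite generating set $S\subset\supp m$. For large $k$, each $s\in S$ has $m_k(s)>1/T$, and hence $\delta_W(\rho_k(s))\leq e^{-T}$. By (\ref{prod}) and (\ref{inv}), $\delta_W(\rho_k(\gamma))\leq e^{C|\gamma|-T}$ for all $\gamma$. Finally, $Tm_k\{C|\gamma|>T/2\}\to0$.

(2) Let $A^{(k)}\to A$ in the given set. The entries of the elements of $\mathcal L$ span a finite-dimensional space of scalar random variables, taken up to null sets. Let $\phi_1,\dots,\phi_q$ be a basis, and put $\Phi=\max(2,|\phi_1|,\dots,|\phi_q|)$. Then $\log\Phi$ is integrable and $\ell(A^{(k)})\leq C\log\Phi$, so the laws converge. By linear independence and compactness there is $\eta>0$ with
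\[
\P\Big[\Big|\sum_jc_j\phi_j\Big|>\eta\max_j|c_j|\Big]>\eta\qquad\text{for all }c\in\KK^q\setminus\{0\}.
\]
Each entry of $Q_WA^{(k)}P_W$ is a combination of the $\phi_j$, and has modulus at most $e^{-T}$ with probability at least $1-1/T$. For large $k$ its coefficients are therefore at most $e^{-T}/\eta$. Hence $\delta_W(A^{(k)})\leq C\Phi e^{-T}$, and $T\,\P[C\Phi>e^{T/2}]\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sltwo}]
Uniform convergence implies convergence of the laws in $\Plog$. If $\lambda_1=0$ at $A$, continuity follows from upper semi-continuity and $\lambda_1\geq0$. Otherwise, by Corollary \ref{classical}(1), a discontinuity requires $\dim U\leq\dim E$, so $U$ and $E$ are distinct lines. We may therefore assume that $A=\diag(a,a^{-1})$ with $\E\log|a|>0$, $U=\KK(1,0)$ and $E=\KK(0,1)$.

Suppose that (\ref{overshoot}) holds. There are $c>0$, $M=M_k\to\infty$ and $t=t_k\geq1$ with $\P[|a|<1/(Mt)]\geq c\theta>0$, where $\theta=\P[\|A\|>t]$. In particular $\theta\to0$. Choose $\beta\in\KK$ with $|\beta|$ within a constant factor of $1/(t\sqrt M)$. Put
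\[
B=\begin{pmatrix}a&\beta(a^{-1}-a)\\0&a^{-1}\end{pmatrix}\ \text{ if }\|A\|\leq t,\qquad
B=\begin{pmatrix}a&0\\a/\beta&a^{-1}\end{pmatrix}\ \text{ if }|a|<\frac1{Mt},
\]
and $B=A$ otherwise. Then $\|B-A\|_\infty=O(M^{-1/2})$. Matrices of the first kind preserve $U$ and $E_k=\KK(\beta,1)$, and those of the second kind send $U$ to $E_k$. So $(U,E_k,\lfloor1/\theta\rfloor)$ is a Kifer sequence, and $A$ is a discontinuity point.

Conversely, suppose that $B=B_k\to A$ uniformly and that there is a Kifer sequence. By (\ref{dims}), $U_k=\KK(1,\alpha)$ and $E_k=\KK(\beta,1)$ with $\alpha,\beta\to0$. Write $B=\left(\begin{smallmatrix}p&b\\b'&q\end{smallmatrix}\right)$, and put
\[
r=\max(|\alpha|,|\beta|,e^{-T}),\qquad\ve=\max(\|B-A\|_\infty,\sqrt r),\qquad t=5\ve/r.
\]
Then $\ve\to0$ and $t\to\infty$. Take $k$ large. If $\delta_{U_k}(B)$ and $\delta_{E_k}(B)$ are at most $e^{-T}$, then
\[
|\alpha(p-q)+b\alpha^2-b'|\leq2e^{-T},\qquad|\beta(p-q)+b-b'\beta^2|\leq2e^{-T},
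\]
so $\max(|\alpha|,|\beta|)\,|p-q|\leq4\ve$. When $r>e^{-T}$ this gives $\|A\|\leq|p-q|+2\leq t$, and so $\P[\|A\|>t]\leq1/T$ by (K1). When $r=e^{-T}$, the same bound follows from $t\geq e^{T/2}$ and (\ref{ui}).

If $\delta(B;U_k,E_k)\leq e^{-T}$, then $|p+b\alpha-\beta(b'+q\alpha)|\leq2e^{-T}$, so $|p|\leq4r+r^2|q|$. Since $1/2\leq|pq|\leq2$, this forces $|p|\leq5r$ and $|q|\geq1/(10r)$. Thus $|a|<11r=1/(Mt)$, where $M=1/(55\ve)\to\infty$. By (K2), $\P[|a|<1/(Mt)]\geq c/T\geq c\,\P[\|A\|>t]$, which proves (\ref{overshoot}).
\end{proof}

\subsection{Flat bundles over hyperbolic surfaces}
Write $|\gamma|_o=1+d_{\HH^2}(o,\gamma o)$. We use the discretization of Furstenberg and Lyons--Sullivan \cite{Fur,LS}, together with the geodesic tracking form of Oseledets' theorem \cite{Kai}. For the moment bound in the presence of cusps, see \cite[\S3]{DD}.

\begin{fact}\label{discr}
There are a probability measure $m$ on $\Gamma$, whose support generates $\Gamma$ and which satisfies $\sum|\gamma|_o\,m(\gamma)<\infty$, and a number $v>0$ with the following property. If $\gamma_1,\gamma_2,\dots$ are independent with law $m$, then almost surely $d_{\HH^2}(\gamma_1\cdots\gamma_no,r(nv))=o(n)$ for a random geodesic ray $r$, whose endpoint has absolutely continuous law.
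\end{fact}

When there are cusps, word length can be exponentially larger than $|\gamma|_o$, so Theorem \ref{families}(1) does not apply directly.

\begin{proof}[Proof of Theorem \ref{flat}]
Remove from $\HH^2$ an invariant family of uniformly separated horoballs, not containing $o$, so that $\Gamma$ acts cocompactly on the rest. Cut the segment $[o,\gamma o]$ where it enters and leaves horoballs, and into pieces of length at most one outside them. Each cut point lies within a bounded distance of $\Gamma o$. The ends of an excursion of length $t$ are at horocyclic distance $2\sinh(t/2)$. Hence there is a finite set $S\subset\Gamma$ such that every $\gamma$ can be written as
\begin{equation}\label{word}
\gamma=s_1^{n_1}\cdots s_q^{n_q},\qquad s_j\in S,\quad n_j\geq1,\qquad\sum_j(1+\log n_j)\leq C|\gamma|_o,
\end{equation}
where $n_j=1$ unless $s_j$ is parabolic.

Let $\rho_k\to\rho$ in $\Hom_0$. Suppose that a $d\times d$ matrix $g$ has eigenvalues of modulus one. Newton interpolation of $z^n$ at these eigenvalues and the Cayley--Hamilton theorem give $g^n=\sum_{j<d}c_jg^j$ with $|c_j|\leq C_dn^d$. Since $\delta_W$ is a seminorm, for parabolic $s\in S$ we get
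\[
\|\rho_k(s)^{\pm n}\|\leq Cn^d,\qquad\delta_W(\rho_k(s)^n)\leq Cn^d\,\delta_W(\rho_k(s)).
\]
Combining this with (\ref{word}) and (\ref{prod}) gives, for all $\gamma$, $k$ and $W$,
\begin{equation}\label{cusp}
\ell(\rho_k(\gamma))\leq C|\gamma|_o,\qquad\delta_W(\rho_k(\gamma))\leq e^{C|\gamma|_o}\max_{s\in S}\delta_W(\rho_k(s)).
\end{equation}

Let $\check m$ be the image of $m$ under inversion, and put $\mu_k=(\rho_k)_*\check m$ and $\mu=\rho_*\check m$. By (\ref{cusp}), $\mu_k\to\mu$. Let $W$ and $T$ be as in Lemma \ref{crit}. Each $s\in S$ is a fixed word in atoms of $\check m$ and their inverses, so $\delta_W(\rho_k(s))\leq Ce^{-T}$ for large $k$. By (\ref{cusp}) and the moment bound on $m$, the condition of Lemma \ref{crit} holds. The same applies to each $\wedge^i\rho_k$, so $\lambda_i(\mu_k)\to\lambda_i(\mu)$ for all $i$.

It remains to compare these exponents with the $\chi_i$. Almost every geodesic satisfies (\ref{chi}) and, by the ergodic theorem, $d_{\HH^2}(r(t),\Gamma o)=o(t)$. By the first bound in (\ref{cusp}), the limit (\ref{chi}) is unchanged if $\gamma_to$ is replaced by any orbit point at distance $o(t)$ from $r(t)$. In this form the statement depends only on the endpoint of $r$, so it holds for Lebesgue almost every endpoint. Fact \ref{discr} now gives $\lambda_i(\rho_*\check m)=v\chi_i(\rho)$ for every $\rho\in\Hom_0$, and the theorem follows.
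\end{proof}

\end{document}
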